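\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\dist}{\operatorname{dist}}

\title{The volume cocycle, biased surfaces and their mixing times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 60J27, 82C24}
\keywords{Height function, volume cocycle, monotone surface, mixing time, cutoff, hydrodynamic limit}

\begin{document}
\begin{abstract}
A biased surface gains unit cubes at rate $1$ and loses them at rate $q<1$. For monotone surfaces in the box $[n]^D$ this chain is known to mix rapidly when $D\le 3$ or when the bias is strong. Chandgotia and Meyerovitch showed that on $3$-colorings the volume cocycle outweighs entropy. We localize their idea at the top of the surface and turn it into a Lyapunov function. It follows that in every dimension and for every bias the chain has a spectral gap bounded away from zero, a mixing time of order $n$, and a cutoff. We also prove that the dynamics on the whole lattice has a deterministic hydrodynamic limit, a question left open by Rezakhanlou, and that its speed is positive exactly at the non-frozen slopes. In the opposite direction, we exhibit floors and ceilings between which a biased surface mixes slowly.
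\end{abstract}
\maketitle

\section{Introduction}
A monotone surface in the box $[n]^D$ bounds a set $I$ of unit cubes which is closed downwards in every coordinate. Fix $0<q<1$. In the \emph{biased dynamics}, each cube that can be added to $I$ without destroying this property is added at rate $1$, and each cube that can be removed is removed at rate $q$. The stationary measure gives $I$ a weight proportional to $q^{-|I|}$. For $D=2$ this is the asymmetric exclusion process on a segment, and for $D=3$ it is a dynamics on boxed plane partitions.

The case $D=2$ is well understood. The mixing time is of order $n$ \cite{BBHM}, there is a cutoff \cite{LL}, and its profile is known \cite{BN}. Greenberg, Pascoe and Randall \cite{GPR} (see also \cite{GRS}) studied the chain in every dimension. They proved rapid mixing when $1/q$ exceeds a threshold which grows with $D$, and left the case of a weaker bias open. For $D=3$ and every $q$, Caputo, Martinelli and Toninelli \cite{CMT} obtained a spectral gap which is uniform in the boundary conditions, and a mixing time of order $n$ up to logarithmic factors. Their proof uses non-intersecting paths. Does a weak bias suffice when $D\ge4$? Are the logarithms needed when $D=3$? Is there a cutoff beyond $D=2$? As far as we know these questions have remained open.

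A related question concerns the dynamics on the whole lattice. Rezakhanlou proved that the rescaled surface converges to the solution of a Hamilton--Jacobi equation when $q=0$ \cite{Rez1} and when the surface is one-dimensional \cite{Rez2}. In the remaining cases he showed only that the limit points solve such an equation with a possibly random Hamiltonian \cite{Rez2}. Deterministic limits without convexity were later found for special models with explicit stationary measures \cite{Ler,Zhang}.

Our starting point is an idea of Chandgotia and Meyerovitch \cite[Section 6]{CM}. They considered the cocycle $\hat M$ which assigns to a pair of $3$-colorings the signed volume between their height functions. They proved that an adapted shift-invariant Markov random field whose cocycle has a non-zero $\hat M$-component is frozen. The reason is that passing to the maximal height function gains more volume than the number of competing patterns can pay for, however small the coefficient of $\hat M$. The biased dynamics is reversible for a multiple of this cocycle. We apply the comparison of volume and entropy to the cone below each single cube. It shows that a completed cone stays nearly complete and that a nearly complete cone heals. These two soft facts are enough for sharp bounds.

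The results are arranged as follows. They hold for a family of height functions, described in Section \ref{sec:background}, which includes monotone surfaces, $3$-colorings and integer Lipschitz functions. Section \ref{sec:peak} proves the two facts above. In Section \ref{sec:mixing} we deduce that every region with a single maximal cube, for instance a box, has a uniform spectral gap and a mixing time at most linear in its depth (Theorem \ref{thm:mixing}). In Section \ref{sec:cutoff} we prove the matching lower bound and a cutoff with window $O(\sqrt n\log n)$ (Theorem \ref{thm:cutoff}). This answers the three questions. Section \ref{sec:hydro} establishes the hydrodynamic limit (Theorem \ref{thm:hydro}). Section \ref{sec:slow} shows that in high dimension the assumption on the region cannot simply be dropped.

Several of our tools come from elsewhere. Exponential weights were used for this chain in \cite{GPR}, and comparison with a blocking measure is the method of \cite{BBHM} for $D=2$. The combination of a martingale bound with approximate additivity is used for percolation games by Garnier and Ziliotto \cite{GZ}. Related variance bounds for growing surfaces appear in \cite{Cha}. The passage from planes to viscosity solutions follows \cite{BS,Rez2}.

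\section{Background and Notation}\label{sec:background}
Here we fix the model and record its elementary properties.

\subsection{Height functions and lower sets}
Let $d\ge1$ and let $\Pi\subset\R^d$ be a convex polytope with integer vertices and non-empty interior. Put $w(a):=\max_{\rho\in\Pi}\langle\rho,a\rangle$. A \emph{height function} is a map $h:\Z^d\to\Z$ such that
$$h(y)-h(x)\le w(y-x)\quad\text{for all }x,y\in\Z^d.$$
We call the points of $\Z^{d+1}=\Z^d\times\Z$ \emph{cubes}, and write $\e:=(0,1)$ for the vertical unit vector. The set
$$\Gamma:=\{(a,b)\in\Z^d\times\Z~:~b\ge w(a)\}$$
consists of the lattice points of a pointed rational cone. Order the cubes by declaring $z\le z'$ when $z'-z\in\Gamma$. A set of cubes is a \emph{lower set} if it is closed downwards. A map $h$ is a height function if and only if $\{(x,k):k\le h(x)\}$ is a lower set, and we identify the two. The main examples are:
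\begin{enumerate}
\item $\Pi$ is the simplex with vertices $0,e_1,\ldots,e_d$. In the coordinates $(b,b-a_1,\ldots,b-a_d)$ the order is the coordinatewise order of $\Z^D$, $D=d+1$. This gives monotone surfaces.
\item $\Pi=[0,1]^d$. Then $2h(x)-\sum_ix_i$ is a graph homomorphism from $\Z^d$ to $\Z$, and its residue modulo $3$ is a proper $3$-coloring.
\item $\Pi=[-M,M]^d$. This gives the integer $M$-Lipschitz functions.
\end{enumerate}

Let $S$ be the set of non-zero elements of $\Gamma$ which are not sums of two non-zero elements. By Gordan's lemma $S$ is finite. It generates the monoid $\Gamma$, and its elements are primitive vectors. Fix a linear functional $\ell$ and a number $B$ with
$$1\le\ell(s)\le B\quad\text{for all }s\in S.$$
Each $z\in\Gamma$ is a sum of at most $\ell(z)$ elements of $S$, so its Euclidean norm satisfies $|z|\le C\ell(z)$. Here and below $c,C$ denote positive constants which depend only on $\Pi$, $\ell$ and $q$. Any further dependence is shown by a subscript.

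\subsection{The volume cocycle and the biased dynamics}
For lower sets $I,I'$ which differ in finitely many cubes, the \emph{volume cocycle} is
$$\hat M(I,I'):=|I'\setminus I|-|I\setminus I'|.$$
In example (2) this is the cocycle of \cite{CM}, up to a factor $2$. A cube $z\notin I$ is \emph{addable} if $z-s\in I$ for all $s\in S$. A cube $z\in I$ is \emph{removable} if $z+s\notin I$ for all $s\in S$. In the \emph{biased dynamics} $(I_t)$, addable cubes are added at rate $1$ and removable cubes are removed at rate $q\in(0,1)$. These rates satisfy detailed balance for the cocycle $\log(1/q)\hat M$. A \emph{floor} is a lower set $F\subset I_0$ whose cubes are never removed. The dynamics is \emph{free} if $F=\emptyset$. It is a finite range spin system, so its law is determined by the rates \cite{Lig}.

We use one graphical construction for each direction $s\in S\cup\{\e\}$. The cosets of $\Z s$ are called \emph{lines}. They form a copy of $\Z^d$, in which we measure distances. Two lines are \emph{neighbors} if they differ by an element of $\pm S\cup\{0\}$. A line is totally ordered, so it holds at most one addable and one removable cube. Give each line Poisson clocks of rates $1$ and $q$. When the first rings, add the addable cube if there is one. When the second rings, remove the removable cube if there is one and it is not in $F$.

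\begin{lemma}\label{lem:compare}\textbf{(``Local comparison'')}
Given a line $L$ and times $t\le t'$, there is a random radius $R$, determined by the clocks during $(t,t']$, with $\PP(R>r)\le e^{-cr}$ for $r\ge C_0(t'-t)$ and the following property. Let $I,I'$ be trajectories driven by the same clocks, with floors $F\subset F'$. If $I_t\subset I'_t$ on all lines within distance $R$ of $L$, then $I_{t'}\subset I'_{t'}$ on $L$.
\end{lemma}
\begin{proof}
Suppose that the inclusion holds on all neighbors of a line just before it rings. A cube added to $I$ either lies in $I'$ or is added to it. A cube removed from $I'$ either lies outside $I$ or is removed from it. So the inclusion survives the ring.

A failure on $L$ at time $t'$ can therefore be traced back to a failure at time $t$ along a sequence of rings. These occur at decreasing times, the first is on $L$, and successive ones are on neighboring lines. Let $R$ be a suitable constant times the maximal length of such a sequence. The expected number of sequences of length $k$ is at most $(C(t'-t))^k/k!$, which gives the tail bound.
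\end{proof}

In particular the dynamics is \emph{monotone}: if $F\subset F'$ and $I_0\subset I_0'$, then $I_t\subset I'_t$ for all $t$.

\subsection{Peaks, holes and mixing times}
The \emph{peak} at a cube $z$ is $z+Q$, where $Q:=-\Gamma$. A \emph{hole} is a finite set $J\subset Q$ such that $Q\setminus J$ is a lower set. Put
$$\dep(J):=\max_{z\in J}\ell(-z),\qquad\dep(\emptyset):=0.$$

No cube $z\notin Q$ is addable for a subset of $Q$. Indeed $-z$ violates the inequality defining some facet of the cone, this facet contains some $s\in S$, and so $z-s\notin Q$. Further, $Q\setminus J$ has at most $1+|S||J|$ removable cubes, since each one other than $0$ lies in $J-S$. Hence if the free dynamics starts from $Q\setminus J_0$, then $J_t:=Q\setminus I_t$ is a non-explosive irreducible Markov chain on the countable set of holes. We call it the \emph{hole process}.

Given a non-empty hole $\Lambda$, the \emph{dynamics in $\Lambda$} is the one with floor $Q\setminus\Lambda$. Its states are the holes $J\subset\Lambda$, and it is reversible for $\pi_\Lambda(J)\propto q^{|J|}$. Let
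$$\Delta_\Lambda(t):=\max_{J}\|\PP_J(J_t\in\cdot)-\pi_\Lambda\|_{TV},\qquad t_\Lambda(\epsilon):=\inf\{t:\Delta_\Lambda(t)\le\epsilon\}.$$
In example (1), the box $[n]^D$ is a translate of a hole with depth of order $n$, and we recover the chain of the introduction. In example (2), the hole $\{z:-n\e\le z\le0\}$ gives the homomorphisms on $\{\|x\|_1\le n\}$ with a constant boundary value.

\section{The volume cocycle below a peak}\label{sec:peak}
We begin with the local form of the fact that volume beats entropy. For higher-dimensional partitions much sharper counts are known \cite{BPA}, but finiteness is all we need.

\begin{lemma}\label{lem:finite}
For every $q\in(0,1)$ the sum $Z(q):=\sum_Jq^{|J|}$ over all holes is finite.
\end{lemma}
\begin{proof}
Let $Z_m$ be the sum of $q^{|U|}$ over the finite sets $U\subset\Z_+^m$ which are closed downwards in each coordinate. Then $Z_1=(1-q)^{-1}$. The slices of $U$ along the last coordinate are nested, so $U$ is determined by the multiset of its non-empty slices. Letting $U'$ run over the possible non-empty slices,
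$$Z_m\le\prod_{U'}\frac1{1-q^{|U'|}}\le\exp\Big(\frac{Z_{m-1}}{1-q}\Big).$$
Thus every $Z_m$ is finite.

Now write $S=\{s_1,\ldots,s_m\}$. For $z\in\Gamma$ let $\sigma(z)$ be the lexicographically least $k\in\Z_+^m$ with $\sum_ik_is_i=z$. Suppose that $k\in\Z_+^m$ is coordinatewise at most $\sigma(z)$, and put $z':=\sum_i k_is_i$. Then $z'\le z$. Also $k=\sigma(z')$, since otherwise $\sigma(z)-k+\sigma(z')$ would be a smaller representation of $z$. So $J\mapsto\sigma(-J)$ is a size-preserving injection from holes to downward closed subsets of $\Z_+^m$, and $Z(q)\le Z_m$.
\end{proof}

Consequently the hole process is positive recurrent, with stationary measure $\pi(J)=q^{|J|}/Z(q)$. Put $\beta_k:=Z(\sqrt q)\,q^{k/2}$. All our normalizing constants are at least $1$, so
\begin{equation}\label{eq:tail}
\pi(|J|\ge k)\le\beta_k\quad\text{and}\quad\pi_\Lambda(|J|\ge k)\le\beta_k.
\end{equation}

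\begin{lemma}\label{lem:stable}\textbf{(``A completed peak is stable'')}
Let $z_0<z_1<\cdots<z_k$ be cubes with $z_k\in I_0$. Then $\PP(z_0\notin I_t)\le\beta_k$ for all $t\ge0$.
\end{lemma}
\begin{proof}
The set $I_0$ contains $z_k+Q$. By monotonicity $I_t\supset z_k+(Q\setminus J_t)$, where $(J_t)$ is a stationary hole process. If $z_0\notin I_t$, then $z_k+J_t$ contains all of $z_0,\ldots,z_k$. Now apply \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:heal}\textbf{(``A nearly complete peak heals'')}
For all $K$ and $H$ there is $T>0$ with the following property. If $z_0<\cdots<z_K$, and $I_0$ contains every $y\le z_K$ with $\ell(z_K-y)\ge H$, then $\PP(z_0\notin I_T)\le2\beta_K$.
\end{lemma}
\begin{proof}
Argue as before, with the hole process started from $\{z\in Q:\ell(-z)<H\}$. Its law converges to $\pi$, so $\PP(|J_T|\ge K)\le2\beta_K$ for some $T$ depending on $K$ and $H$.
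\end{proof}

\section{Surfaces with one peak mix in linear time}\label{sec:mixing}
The first of our main results is the following.

\begin{thm}\label{thm:mixing}
For every $\Pi$ and every $q\in(0,1)$ there are $c,C>0$ such that
$$\Delta_\Lambda(t)\le Ce^{C\dep(\Lambda)-ct}$$
for all non-empty holes $\Lambda$ and all $t\ge0$. In particular the spectral gap of the dynamics in $\Lambda$ is at least $c$, and $t_\Lambda(\epsilon)\le C(1+\dep(\Lambda)+\log(1/\epsilon))$.
\end{thm}

We obtain it from a drift inequality. Let
$$\theta:=\frac{\log(1/q)}{4B},\qquad W(J):=\sum_{z\in J}e^{\theta\ell(-z)}.$$
Note that $|J|\le W(J)\le Ce^{C\dep(J)}$, and that the sublevel sets of $W$ are finite.

\begin{prop}\label{prop:drift}
There are $T,C_1>0$ such that for every hole $J$ the hole process satisfies
$$\E_JW(J_T)\le\tfrac12W(J)+C_1.$$
\end{prop}

The proof charges each cube missing at time $T$ to a cube missing at time $0$. If the latter is much deeper, the weights give an exponential gain. If it is much higher, the previous section gives an exponentially small probability. In both cases the number of choices is only polynomial, and it does not involve $T$.

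\begin{proof}
Let $K$ be a large integer, to be fixed at the end. Put $H:=(B+1)K$, and take $T$ from Lemma \ref{lem:heal}. Consider $z\in Q$ with $\ell(-z)>BK$. Choose a chain
$$z=z_0<z_1<\cdots<z_r=0$$
with steps in $S$. Then $r\ge\ell(-z)/B>K$. Let
$$U(z):=\{y\le z_K~:~H\le\ell(z_K-y)<H+B\}.$$
We claim that
\begin{equation}\label{eq:charge}
\PP_J(z\in J_T)\le\sum_{y\in U(z)}1_J(y)+\sum_{k=K}^r2\beta_{k-1}1_J(z_k)+\beta_r.
\end{equation}
This is trivial if $J$ meets $U(z)$, so assume that it does not. Every $y\le z_K$ with $\ell(z_K-y)\ge H$ is joined to $z_K$ by a chain with steps in $S$, and this chain visits $U(z)$. Hence every such $y$ lies in $Q\setminus J$. If $z_K\in J$, then \eqref{eq:charge} follows from Lemma \ref{lem:heal}. Otherwise let $k\ge K$ be the largest index with $z_k\notin J$. Lemma \ref{lem:stable} bounds the probability by $\beta_k$, and either $k=r$ or $z_{k+1}\in J$. This proves \eqref{eq:charge}.

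Multiply \eqref{eq:charge} by $e^{\theta\ell(-z)}$ and sum over $z$. We treat the three terms in turn, with constants $C$ independent of $K$.
\begin{enumerate}
\item If $y\in U(z)$, then $\ell(z-y)\ge H-BK=K$ and $|z-y|\le CK$. So $e^{\theta\ell(-z)}\le e^{-\theta K}e^{\theta\ell(-y)}$, and a given $y$ occurs for at most $CK^{d+1}$ cubes $z$.
\item We have $\ell(z_k-z)\le Bk$ and $|z_k-z|\le Ck$. So $e^{\theta\ell(-z)}\le q^{-k/4}e^{\theta\ell(-z_k)}$, and a given cube equals $z_k$ for at most $Ck^{d+1}$ cubes $z$.
\item We have $\beta_re^{\theta\ell(-z)}\le Ce^{-\theta\ell(-z)}$, which is summable over $Q$.
\end{enumerate}
The finitely many $z\in Q$ with $\ell(-z)\le BK$ contribute at most a constant depending on $K$. Altogether
$$\E_JW(J_T)\le C\Big(K^{d+1}e^{-\theta K}+\sum_{k\ge K}k^{d+1}q^{k/4}\Big)W(J)+C_K.$$
For large $K$ the coefficient of $W(J)$ is at most $1/2$.
\end{proof}

\begin{lemma}\label{lem:hit}
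Let $\tau$ be the first time at which the hole process is empty. Then
$$\PP_J(\tau>t)\le Ce^{C\dep(J)-ct}.$$
\end{lemma}
\begin{proof}
This is the usual Foster--Lyapunov argument. Since $\{W\le4C_1\}$ is finite, there is $\delta>0$ with $\PP_J(J_T=\emptyset)\ge\delta$ on this set. Put $a:=2C_1/\delta$. Let $V(J):=W(J)+a$ for $J\ne\emptyset$, and $V(\emptyset):=0$. For $J\neq\emptyset$, Proposition \ref{prop:drift} gives
$$\E_JV(J_T)\le\begin{cases}\frac12W(J)+a-C_1&\text{if }W(J)\le4C_1,\\[2pt] \frac34W(J)+a&\text{if }W(J)>4C_1.\end{cases}$$
In both cases the right-hand side is at most $\gamma V(J)$ for a constant $\gamma<1$. Since $V\ge1$ on non-empty holes, iteration yields $\PP_J(\tau>jT)\le\gamma^jV(J)$.
\end{proof}

The theorem now follows by coupling.

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Run the dynamics in $\Lambda$ from all initial states, together with the hole process started from $\Lambda$, using the same clocks. By monotonicity the last hole contains all the others. At time $\tau$ all copies of the dynamics in $\Lambda$ are therefore at $\emptyset$, and they agree from then on. Hence $\Delta_\Lambda(t)\le\PP_\Lambda(\tau>t)$, and Lemma \ref{lem:hit} applies. The spectral gap $g$ of a finite reversible chain satisfies $e^{-gt}\le2\Delta_\Lambda(t)$ for all $t$ \cite{LP}, so $g\ge c$.
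\end{proof}

\textbf{Remark:} In discrete time, a step of the chain on $[n]^D$ picks one of the $O(n^{D-1})$ vertical lines meeting the box and attempts an addition or a removal there. Such steps are the rings of our clocks, so this chain mixes in $O(n^D)$ steps for every $q<1$. The order is optimal, since by \eqref{eq:tail} almost all the cubes have to be added.

\section{Surfaces with one peak have a cutoff}\label{sec:cutoff}
Next we show that the linear bound is sharp and that the convergence is abrupt.

\begin{thm}\label{thm:cutoff}
Let $0<\epsilon<1/2$. Every hole $\Lambda$ of depth $n\ge2$ satisfies
$$t_\Lambda(1-\epsilon)\ge cn-C_\epsilon\sqrt n\log n\qquad\text{and}\qquad t_\Lambda(\epsilon)-t_\Lambda(1-\epsilon)\le C_\epsilon\sqrt n\log n.$$
In particular there is a cutoff along every sequence of holes whose depths tend to infinity.
\end{thm}

It would not be enough to control the height function, because a thin hole can be deep. We control instead the lengths of the hole along the directions of $S$. This is the reason for having several graphical constructions.

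\begin{lemma}\label{lem:conc}\textbf{(``Concentration along a line'')}
Fix any floor, any initial lower set and a line $L$ in a direction $s\in S\cup\{\e\}$. Let $N_t$ be the number of additions minus the number of removals on $L$ up to time $t$. Then for all $p\ge2$,
$$\|N_t-\E N_t\|_p\le C_p\sqrt{t+1}\,\log(t+2).$$
\end{lemma}
\begin{proof}
If $L$ is initially empty or full then $N_t=0$, so assume that it is neither. Use the construction in direction $s$, and cut $[0,t]$ into $\lceil t\rceil$ intervals of length at most $1$. Replace the clocks in the $j$-th interval by independent copies. Call the new trajectory $I'$ and the new count $N_t'$.

Let $t_j$ be the end of that interval, and let $R$ be the radius of Lemma \ref{lem:compare} for $L$ and $(t_j,t]$. For each line, count its rings during the $j$-th interval in both versions. Let $X$ be the maximum of these counts over the lines within distance $R$ of $L$. On those lines
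$$I_{t_j}-Xs\subset I'_{t_j}.$$
Translation by a multiple of $s$ preserves each line. So after time $t_j$, the translate $I-Xs$ is a trajectory driven by the same clocks as $I'$, with floor $F-Xs\subset F$. Lemma \ref{lem:compare} gives $N_t-X\le N_t'$. By symmetry $|N_t-N_t'|\le X$.

Given $R$, the variable $X$ is the maximum of at most $C(R+1)^d$ Poisson variables with mean at most $4$. Hence $\|X\|_p\le C_p\log(t+2)$. Expose the intervals one at a time. By Jensen's inequality the same bound holds for each martingale difference $\xi_j$ of $N_t$. The inequalities of Burkholder and Minkowski give
$$\|N_t-\E N_t\|_p\le C_p\Big(\sum_j\|\xi_j\|_p^2\Big)^{1/2},$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
For a hole $J$ let $A(J):=\sum_{s\in S}|J\cap\Z s|$. If $z\in J$ and $-z=\sum_sk_ss$ with $k_s\in\Z_+$, then $z\le-k_ss\le0$ for each $s$. So $|J\cap\Z s|>k_s$, and therefore
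\begin{equation}\label{eq:arms}
\dep(J)/B\le A(J)\le|S||J|.
\end{equation}

Let $(J_t)$ be the dynamics in $\Lambda$ started from $J_0=\Lambda$. Put $t:=t_\Lambda(1-\epsilon)$ and $\omega:=\sqrt n\log n$. By Theorem \ref{thm:mixing}, $t\le Cn$. Applying Lemma \ref{lem:conc} to each summand of $A$, we get
\begin{equation}\label{eq:armconc}
\|A(J_t)-\E A(J_t)\|_2\le C\omega.
\end{equation}
By \eqref{eq:tail} and \eqref{eq:arms} there is $a_\epsilon$, independent of $\Lambda$, with $\pi_\Lambda(A>a_\epsilon)\le\epsilon/2$. Since $\Delta_\Lambda(t)\le1-\epsilon$, we have $\PP(A(J_t)\le a_\epsilon)\ge\epsilon/2$. Together with \eqref{eq:armconc} and Chebyshev's inequality this forces
$$\E A(J_t)\le C_\epsilon\omega.$$
Each summand of $A$ decreases at rate at most $1$, so $\E A(J_t)\ge n/B-|S|t$. The first assertion follows.

By Markov's inequality and \eqref{eq:arms}, $\dep(J_t)\le C_\epsilon\omega$ with probability at least $1-\epsilon/2$. From time $t$ on, our hole is contained in the hole process started from $J_t$. By Lemma \ref{lem:hit}, and after enlarging $C_\epsilon$, it has visited $\emptyset$ by time $t+C_\epsilon\omega$ with probability at least $1-\epsilon$. It contains the holes started from all other states, so all copies have coalesced on this event. Thus $t_\Lambda(\epsilon)\le t+C_\epsilon\omega$.
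\end{proof}

\section{The hydrodynamic limit is deterministic}\label{sec:hydro}
We turn to the free dynamics of height functions on $\Z^d$. Throughout this section we use the construction in direction $\e$, so the lines are the sites of $\Z^d$.

Let $v:\R^d\to\R$ be Lipschitz. A continuous function $u$ on $[0,\infty)\times\R^d$ is a \emph{viscosity solution} of $\partial_tu=v(\nabla u)$ if the following holds for every smooth $\phi$ at positive times: $\partial_t\phi\le v(\nabla\phi)$ at each local maximum of $u-\phi$, and $\partial_t\phi\ge v(\nabla\phi)$ at each local minimum. There is at most one Lipschitz viscosity solution with given initial values \cite{Ishii}.

\begin{thm}\label{thm:hydro}
There is a Lipschitz function $v:\R^d\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $v$ vanishes off the interior of $\Pi$, and $v(\rho)\ge c\dist(\rho,\partial\Pi)$ for $\rho\in\Pi$.
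\item Let $h^n_0$ be height functions such that $n^{-1}h_0^n(\lfloor nx\rfloor)\to u_0(x)$ locally uniformly. Then almost surely
$$u^n(t,x):=n^{-1}h^n_{nt}(\lfloor nx\rfloor)$$
converges locally uniformly to the Lipschitz viscosity solution of $\partial_tu=v(\nabla u)$ with $u(0,\cdot)=u_0$.
\end{enumerate}
\end{thm}

We first study planes. For $\rho\in\Pi$ the map $h^\rho(x):=\lfloor\langle\rho,x\rangle\rfloor$ is a height function, because $w$ is integer valued on $\Z^d$. Denote its evolution by $h^\rho_t$.

\begin{lemma}\label{lem:plane}\textbf{(``A plane moves at a constant speed'')}
There is a Lipschitz function $v:\Pi\to\R$ such that for all $\rho\in\Pi$, $x\in\Z^d$, $t\ge0$ and $p\ge2$,
$$\|h_t^\rho(x)-\langle\rho,x\rangle-tv(\rho)\|_p\le C_p(t+1)^{2/3}.$$
\end{lemma}
\begin{proof}
Let $\mu_\rho(t):=\E h_t^\rho(0)$ and $Y_t(x):=h^\rho_t(x)-h^\rho(x)-\mu_\rho(t)$. The function $h^\rho(x+\cdot)-h^\rho(x)$ lies between $h^\rho$ and $h^\rho+1$. By monotonicity and translation invariance, $0\le\E Y_t(x)\le1$. Lemma \ref{lem:conc} then gives
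\begin{equation}\label{eq:Y}
\|Y_t(x)\|_p\le C_p\sqrt{t+1}\,\log(t+2).
\end{equation}

Let $t,t'\ge1$ be integers. Let $R$ be the radius of Lemma \ref{lem:compare} for the site $0$ and the interval $(t,t+t']$, and put $Y^*:=\max_{|x|\le R}|Y_t(x)|$. Since $R$ is independent of $Y_t$, \eqref{eq:Y} with $p=12d$ yields
$$\E Y^*\le C\big(\E(R+1)^d\big)^{1/p}\sqrt{t+1}\,\log(t+2)\le C(t+t')^{2/3}.$$
Start a copy $\tilde h$ of the dynamics from $h^\rho$ at time $t$. Comparing $h^\rho_t$ with vertical translates of $h^\rho$ by Lemma \ref{lem:compare}, we find
$$|h^\rho_{t+t'}(0)-\mu_\rho(t)-\tilde h_{t+t'}(0)|\le Y^*+1.$$
Taking expectations,
\begin{equation}\label{eq:additive}
|\mu_\rho(t+t')-\mu_\rho(t)-\mu_\rho(t')|\le C(t+t')^{2/3}.
\end{equation}
The case $t=t'$ shows that $\lim_k2^{-k}\mu_\rho(2^kt)$ exists and is within $Ct^{2/3}$ of $\mu_\rho(t)$. By \eqref{eq:additive} this limit is additive in $t$, so it has the form $tv(\rho)$. For real $t$ we have $|\mu_\rho(t)-\mu_\rho(\lfloor t\rfloor)|\le2$. With \eqref{eq:Y} this proves the stated bound.

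Finally $|h^\rho-h^{\rho'}|\le r|\rho-\rho'|+1$ on the ball of radius $r$. By Lemma \ref{lem:compare},
$$|\mu_\rho(t)-\mu_{\rho'}(t)|\le C(t+1)|\rho-\rho'|+2.$$
Dividing by $t$ and letting $t\to\infty$ shows that $v$ is Lipschitz.
\end{proof}

The next lemma is a dynamical counterpart of \cite[Proposition 6.2]{CM}.

\begin{lemma}\label{lem:speed}\textbf{(``Only frozen planes stand still'')}
We have $v=0$ on $\partial\Pi$, and $v(\rho)\ge c\dist(\rho,\partial\Pi)$ on $\Pi$.
\end{lemma}
\begin{proof}
Suppose that $\rho$ lies on a facet of $\Pi$, and let $a$ be an integer outer normal of that facet. Then $h^\rho(x+a)-h^\rho(x)=w(a)$ for all $x$. No height can be raised or lowered, so $v(\rho)=0$.

Now let $\delta:=\dist(\rho,\partial\Pi)>0$, so that $w(a)\ge\langle\rho,a\rangle+\delta|a|$ for all $a$. Let $n\ge1$ and $(a,b)\in\Gamma$. The cube $n\e-(a,b)$ lies above $h^\rho$ only if $b-\langle\rho,a\rangle<n$. This forces $|a|<n/\delta$ and $|b|\le Cn/\delta$. Hence the lower set of $h^\rho$ contains $n\e+(Q\setminus J)$ for a hole $J$ of depth at most $Cn/\delta$. By monotonicity $h^\rho_t(0)\ge n-|J_t|$, where $(J_t)$ is the hole process started from $J$. By Proposition \ref{prop:drift},
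$$\E|J_{jT}|\le2^{-j}W(J)+2C_1.$$
The right-hand side is bounded for $j=\lceil C'n/\delta\rceil$ with a large constant $C'$. So $\mu_\rho(jT)\ge n-C$. Letting $n\to\infty$ gives $v(\rho)\ge c\delta$.
\end{proof}

It remains to pass from planes to general initial data.

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
Extend $v$ by zero outside $\Pi$. By Lemmas \ref{lem:plane} and \ref{lem:speed} it is Lipschitz and satisfies (1).

By the Borel--Cantelli lemma, almost surely the following hold for all rational $\rho\in\Pi$, $x\in\R^d$ and $0\le t<t'$, as $n\to\infty$.
\begin{itemize}
\item[(a)] The site $\lfloor nx\rfloor$ rings at most $2n(t'-t)+o(n)$ times during $(nt,nt']$.
\item[(b)] The radius of Lemma \ref{lem:compare} for this site and interval is eventually at most $C_0n(t'-t)$.
\item[(c)] The dynamics started from $h^\rho$ at time $nt$ has height $n\langle\rho,x\rangle+n(t'-t)v(\rho)+o(n)$ at this site at time $nt'$.
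\end{itemize}
For (c) we use Lemma \ref{lem:plane} with $p=12$. Fix clocks for which all of these hold.

By (a) and the definition of a height function, the functions $u^n$ are asymptotically equicontinuous on compact sets. So every subsequence has a further subsequence converging locally uniformly. Let $u$ be such a limit. It is Lipschitz, $u(0,\cdot)=u_0$, and
\begin{equation}\label{eq:slope}
u(t,y)-u(t,x)\le w(y-x).
\end{equation}
Compare $h^n_{nt}$ with vertical translates of $h^\rho$, using (b) and (c). In the limit,
\begin{equation}\label{eq:planes}
\min_y\big[u(t,y)-\langle\rho,y-x\rangle\big]\le u(t',x)-(t'-t)v(\rho)\le\max_y\big[u(t,y)-\langle\rho,y-x\rangle\big],
\end{equation}
where $y$ ranges over the ball $|y-x|\le C_0(t'-t)$. All terms are continuous in the parameters, so \eqref{eq:planes} also holds for irrational ones.

Suppose that $u-\phi$ has a local maximum at $(t,x)$, with $t>0$. Let $\rho:=\nabla\phi(t,x)$. For $a\in\R^d$ and small $\eta>0$, \eqref{eq:slope} gives
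$$\phi(t,x)-\phi(t,x-\eta a)\le u(t,x)-u(t,x-\eta a)\le\eta w(a).$$
So $\langle\rho,a\rangle\le w(a)$ for all $a$, that is, $\rho\in\Pi$. Uniformly in $|y-x|\le C_0\eta$,
$$u(t-\eta,y)\le u(t,x)-\eta\,\partial_t\phi(t,x)+\langle\rho,y-x\rangle+o(\eta).$$
Insert this in the upper bound of \eqref{eq:planes} for the times $t-\eta<t$. We obtain $\partial_t\phi(t,x)\le v(\rho)$. At a local minimum the argument is the same, with $x+\eta a$ and the lower bound of \eqref{eq:planes}. Hence $u$ is a viscosity solution. By uniqueness the whole sequence converges to it.
\end{proof}

\section{Slowly mixing surfaces with many peaks}\label{sec:slow}
One can also run the dynamics between a floor and an arbitrary \emph{ceiling}, that is, a lower set outside which no cube is added. In view of the uniformity in \cite{CMT}, one might hope that the spectral gap of Theorem \ref{thm:mixing} persists for all ceilings. It does not.

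Recall that the \emph{hard-core model} with activity $\lambda$ gives weight $\lambda^{|U|}$ to each independent set $U$ of a finite graph. We use the following consequence of a theorem of Galvin \cite{Gal}. For fixed $\lambda>0$ and fixed sufficiently large $m$, the mixing time of the Glauber dynamics for this model on the torus $(\Z/k\Z)^m$, $k$ even, grows faster than every power of $k$.

\begin{prop}
Let $\Pi=[0,1]^d$ with $d$ sufficiently large, and let $q=(\sqrt5-1)/2$. There are floors and ceilings, with at most one cube between them over each site and $N\to\infty$ such cubes in total, for which the spectral gap decays faster than every power of $N$.
\end{prop}
\begin{proof}
Take $m$ as above for $\lambda=q$, and let $d\ge2m+1$. If $k\ge8$ is a multiple of $4$, the $k$-cycle is an induced subgraph of $\Z^2$. So $(\Z/k\Z)^m$ is isomorphic to an induced subgraph $G_0$ of $\Z^{2m}\times\{0\}\subset\Z^d$. Form $G$ by adding the sites $x\pm e_d$ for each even $x\in G_0$. Each new site is odd and has only one neighbor in $G$.

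View height functions as homomorphisms to $\Z$. Start with the one equal to $0$ on even sites and $1$ on odd sites. In $G$, allow also the value $2$ at even sites and the value $-1$ at odd sites. This defines a floor and a ceiling, with $N=|G|=2k^m$. The sites carrying the new values form an arbitrary independent set of $G$. Under the stationary measure even sites have activity $1/q$ and odd sites have activity $q$.

Summing over $G\setminus G_0$ changes the activity of the even sites to $q^{-1}(1+q)^{-2}$. This equals $q$, because $q(1+q)=1$. So the marginal on $G_0$ is the hard-core model with activity $q$.

Let $g_0$ be the spectral gap of the discrete-time Glauber dynamics on $G_0$. Its mixing time is at most $Ck^m/g_0$ \cite{LP}, so $g_0$ decays faster than every power of $k$. For a function of the configuration on $G_0$, our Dirichlet form is at most $Ck^m$ times that of the Glauber dynamics, and the variances agree. Hence our spectral gap is at most $Ck^mg_0$.
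\end{proof}

\section{Conclusion and further problems}
The bias entered our estimates through one fact: the volume cocycle defines a finite measure below a peak. Together with monotonicity this determined the order of the mixing time and of the spectral gap in all dimensions. Several finer questions are not answered here.

\subsection{The location of the cutoff}
We have not shown that $t_\Lambda(\epsilon)/n$ converges for the boxes $[n]^D$. The natural candidate for the limit is the time at which the solution in Theorem \ref{thm:hydro} fills the box, as for $D=2$ \cite{LL}. One would have to exclude thin layers which lag behind the macroscopic surface. We also do not know the true order of the window when $D\ge3$.

\subsection{Dependence on the bias}
The time $T$ in Lemma \ref{lem:heal} comes from a convergence theorem, so our constants are not explicit. How do the spectral gap and the speed behave as $q\to1$?

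\subsection{The shape of the speed}
When $q=0$ the speed is concave on $\Pi$ \cite{Rez1}. Does concavity fail for $q$ close to $1$ in high dimension?

\subsection{Other ceilings}
The example of Section \ref{sec:slow} uses a special value of $q$. For which polytopes and which $q$ is the spectral gap uniform over all floors and ceilings?

\end{document}
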